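\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm,algorithmic,enumerate}
\usepackage{hyperref}

\newcommand{\oper}[1]{\mathcal{#1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ws}{W^{\star}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\err}{err}

\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{define}{Definition}

\begin{document}
\title{Matrix Completion at the Information-Theoretic Limit\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
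A generic $n\times n$ matrix of rank $r$ cannot be completed from fewer than $r(2n-r)$ entries, or when some row or column has fewer than $r$ observed entries. We prove that for a product of Gaussian factors sampled at random, these are asymptotically the only obstructions, even for efficient algorithms. For every $\eps>0$ there is a polynomial-time algorithm that, for all ranks $1\le r\le c_\eps n$, recovers the matrix with probability $1-\eps$ from $1+\eps$ times the information-theoretic number of entries. When $r\ge 3.26\log n$, it needs $(2+\eps)rn$ entries, with no logarithmic factor. The algorithm begins with a self-avoiding form of iterative thresholding whose contraction coefficient is the ratio of unknowns to observations. It ends with a linearly convergent sequence of convex problems on tangent spaces.
\end{abstract}

\section{Introduction}

A central question in the recovery of structured signals is how many observations an efficient algorithm needs. For low-rank matrices, the best known instance is matrix completion. One observes the entries of $\Ws\in\R^{n\times n}$ on a random set $\Omega$ and would like to solve
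\begin{equation}\label{eq:mc}
\min_W \sum_{(i,j)\in\Omega}(W_{ij}-\Ws_{ij})^2\quad\text{subject to}\quad \rank(W)\le r .
\end{equation}

Nguyen, Needell and Woolf \cite{NNW} developed greedy methods for finite sums under constraints of this kind. Their low-rank experiments look for the smallest number of measurements at which recovery succeeds. Their theory gives this number up to a constant for Gaussian measurements. It rests on restricted strong convexity, which fails for \eqref{eq:mc}, since a rank-one matrix can vanish on $\Omega$.

In this paper we find the number of observations needed for matrix completion, including the constant. We use the model that is customary in numerical phase diagrams: $\Ws=UV^\top$, where $U,V\in\R^{n\times r}$ have independent standard Gaussian entries, and each entry of $\Ws$ is observed independently with probability $p=\lambda/n$. There are two elementary obstructions to recovery.

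1) \textit{Too few entries in total.} Matrices of rank $r$ form a manifold of dimension $r(2n-r)$. For $r=o(n)$ this forces $\lambda\ge(2-o(1))r$.

2) \textit{Too few entries in one row or column.} A row with fewer than $r$ observations is undetermined even if $V$ is known.

We show that as soon as both obstructions disappear, with an arbitrarily small relative margin in the first, the matrix can be recovered in polynomial time.

The rest of this section reviews earlier work and fixes notation. Section \ref{sec:global} gives an algorithm for approximate recovery, and Section \ref{sec:local} turns an approximate solution into an exact one. Section \ref{sec:main} combines them and states the sharp threshold. Section \ref{sec:concl} discusses what remains open. All proofs are in Section \ref{sec:proofs}.

\subsection{Related work and our contribution}

\textbf{Convex relaxation.} Exact completion by nuclear norm minimization goes back to Cand\`es and Recht \cite{CR} and Cand\`es and Tao \cite{CT}. For $\mu$-incoherent matrices, Ding and Chen \cite{DC} obtained $O(\mu rn\log n\log(2\mu r))$ entries, and Yan et al.\ \cite{Yan} recently reached $O(\mu rn\log n)$. This order is optimal over all incoherent matrices \cite{CT}, so a guarantee near $2rn$ needs a further assumption such as ours. Even with Gaussian measurements, the nuclear norm needs about $6rn$ observations at low rank \cite{DGM,ALMT}.

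\textbf{Greedy and non-convex methods.} Keshavan, Montanari and Oh \cite{KMO} obtain small constant relative error from $O(rn)$ entries, and exact recovery from $O(rn\max\{r,\log n\})$ entries for well-conditioned incoherent matrices. Kelner et al.\ \cite{KLLST} reach almost linear dependence on the rank for random subspaces. Experiments suggest much more. Tanner and Wei \cite{TW} observed that normalized Iterative Hard Thresholding (IHT) succeeds close to $r(2n-r)$ samples. Similar findings are reported for reweighted least squares \cite{KV} and, with Gaussian measurements, for message passing \cite{RG}. Non-rigorous message-passing calculations \cite{KKMSZ} also point to the counting bound. We know of no proof that an efficient algorithm attains this bound from sampled entries.

\textbf{Detection and rigidity.} Thresholds for finding an estimate that is merely correlated with $\Ws$ are studied in \cite{BCN}. Uniqueness of completions is closely related to graph rigidity \cite{SC}. Peled and Peleg \cite{PP} determined when a random graph is rigid in dimension $o(\sqrt n)$. They found the same competition between minimum degree and edge count that appears in Corollary \ref{cor:threshold}, with the same crossover. Their result concerns the rank of a Jacobian and does not give a reconstruction algorithm.

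\textbf{Techniques that we borrow.} Self-avoiding walk estimators come from community detection \cite{Mas,HS}. As in \cite{HS}, we evaluate them by color coding \cite{AYZ}. The relation between message passing and tree-shaped polynomials is developed in \cite{MW}. Our use of Grothendieck's inequality is in the spirit of \cite{GV}, the ordering argument in Lemma \ref{lem:spread} adapts \cite{BGIKS}, and our local iteration is related to the prox-linear method of \cite{CCDDDD}.

\textbf{Contribution.}
\begin{itemize}
\item We determine the sharp threshold for polynomial-time exact completion in the Gaussian model for every rank $r=o(n)$. It equals the information-theoretic threshold (Theorem \ref{thm:main} and Corollary \ref{cor:threshold}).
\item We construct estimators from nested self-avoiding walks. Their mean squared error follows a scalar recursion that contracts at the rate $2r/\lambda$ (Theorem \ref{thm:global}).
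\item We prove that above the counting bound, sampling is stably injective on the tangent space, once rows and columns with few samples are set aside. This gives linear convergence from a spectral-norm neighborhood of constant relative radius (Theorem \ref{thm:local}).
\end{itemize}

\subsection{Notations and assumptions}

\textbf{Notation:} We regard $\Omega$ as a bipartite graph whose $2n$ vertices are the rows and columns. For a vertex $v$, let $w_v\in\R^r$ be the corresponding row of $U$ or $V$, so that $\Ws_{ij}=\inner{w_i,w_j}$. A pair $x=(A,B)$ of $n\times r$ matrices likewise assigns a vector $x_v$ to each vertex. We write $x_S$ for its restriction to a vertex set $S$, and
\[
\norm{x}_{2,1}=\sum_v\norm{x_v}_2,\qquad Jx=AV^\top+UB^\top .
\]
The map $J$ vanishes on the pairs $x^G=(UG,-VG^\top)$, $G\in\R^{r\times r}$.

For a matrix $Z$, the spectral, Frobenius, nuclear and entrywise $\ell_1$ norms are $\norm Z$, $\norm Z_F$, $\norm Z_*$ and $\norm Z_1$. Also $\norm Z_{\infty\to1}=\max y^\top Zz$ over sign vectors $y,z$, and $Z^+$ is the pseudoinverse. The operator $\oper P_\Omega$ sets the entries outside $\Omega$ to zero.

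The \textit{core} $\oper C$ is the largest vertex set that induces a subgraph of minimum degree at least $3\lambda/4$. It is found by repeatedly deleting vertices of smaller degree. We write $\norm Z_{\oper C}$ for the sum of $|Z_{ij}|$ over observed entries with $i,j\in\oper C$.

The letters $c,C$ denote absolute constants, and a subscript such as $C_\eps$ indicates dependence on a parameter. Running times count real arithmetic operations and singular value decompositions.

\medskip
\noindent\textbf{Assumptions:} Fix $\eps\in(0,1/2]$. The general problem will be reduced to the following case.

\begin{define}[Critical regime]
A sequence of parameters $(n,r,\lambda)$ with $n\to\infty$ is critical if $r/n\to0$, $\lambda\ge\frac12\log n$, and $(2+\eps)r\le\lambda\le4r$.
\end{define}

In this regime we use three independent samples $\Omega_1,\Omega_2,\Omega_3\subseteq\Omega$ with rates
\begin{equation}\label{eq:split}
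p_1=\frac{\alpha r}{n},\quad \alpha=2+\frac\eps2,\qquad p_2=p_3=\frac{\eps r}{4n}.
\end{equation}
They can be generated from $\Omega$ by random thinning, because $p_1+p_2+p_3\le p$.

\section{Self-Avoiding Iterative Thresholding}\label{sec:global}

Given an estimate $W$, IHT forms the proxy $W+p_1^{-1}\oper P_{\Omega_1}(\Ws-W)$ and extracts its leading singular subspaces. The analysis is difficult because $W$ depends on $\Omega_1$. We replace the extraction by matrix products, expand the whole iteration as a polynomial in the data, and discard every monomial that uses a row or column index twice. The following language describes the result.

A \textit{diagram} $D$ is a path on the vertices $0,1,\dots,m$ together with a set of \textit{marks}. A mark is a pair $\{a,b\}$ of vertices with $b-a$ odd. Put $s_e=\mathbf 1\{e\in\Omega_1\}/p_1-1$. When $m$ is odd, the value of $D$ is the matrix
\begin{equation}\label{eq:value}
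Z(D)_{ij}=n^{-(m-1)}\sum_{\phi}\ \prod_{a=1}^m\inner{w_{\phi(a-1)},w_{\phi(a)}}\prod_{\text{marks }\{a,b\}}s_{\{\phi(a),\phi(b)\}} .
\end{equation}
Here $\phi$ ranges over \textit{injective} maps that send even vertices to rows and odd vertices to columns, with $\phi(0)=i$ and $\phi(m)=j$.

We write $DD'$ for concatenation, $D^*$ for reversal, and $[D]$ for $D$ with an added mark joining its two ends. These operations and $Z$ extend linearly to formal sums. Let $\sx$ be a single unmarked edge and let $\sy=\sx+[\sx]$. Then $Z(\sx)=\Ws$ is the unknown, while $Z(\sy)=p_1^{-1}\oper P_{\Omega_1}\Ws$ is observed. If $Z(P)=W$, then $Z(\sy-[P])$ is exactly the IHT proxy.

For a number of iterations $T$, set
\[
\zeta=\frac{r+2}{n},\qquad \vartheta=\zeta\,\frac{1-p_1}{p_1},\qquad \ell=\big\lceil2(3^T+1)\log_2(1/\zeta)\big\rceil .
\]
Algorithm \ref{alg:global} maintains a formal sum $H_t$ that plays the role of an estimated factor. Each iteration has three steps:
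\begin{itemize}
\item Join two copies of $H_t$ and shrink, to obtain an estimate $P_t$ of the matrix.
\item Form the proxy of $P_t$.
\item Multiply $H_t$ by the proxy.
\end{itemize}

\begin{algorithm}[ht]
\caption{Self-avoiding iterative thresholding}\label{alg:global}
\begin{algorithmic}
\STATE \textbf{input:} $\Omega_1$, $\oper P_{\Omega_1}\Ws$, $r$, $p_1$, $T$
\STATE \textbf{initialize:} $H_0=\sy^{\ell}$ and $\mu_0=1+\vartheta+\dots+\vartheta^\ell$
\FOR{$t=0,\dots,T$}
\STATE
\begin{tabular}{ll}
\textbf{estimate:} & $P_t=\mu_t^{-2}\,H_t\,\sy\,H_t^*$\\
\textbf{proxy:} & $Q_t=\sy-[P_t]$\\
\textbf{update:} & $H_{t+1}=Q_tH_t$, \quad $\mu_{t+1}=1+\vartheta(\mu_t-1/\mu_t)$
\end{tabular}
\ENDFOR
\STATE \textbf{output:} the approximation $\widehat W$ of $Z(P_T)$ given by Lemma \ref{lem:color}
\end{algorithmic}
\end{algorithm}

Define the \textit{contraction coefficient} $\kappa=2/\alpha$. Up to a factor $1+o(1)$, it is the number of degrees of freedom divided by $|\Omega_1|$.

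\begin{thm}\label{thm:global}
Fix $\alpha>2$ and $T$. Suppose that $r\to\infty$, $r/n\to0$ and $p_1=\alpha r/n$. Then Algorithm \ref{alg:global} runs in time $n^{C_T}$, and
\[
\E\norm{\widehat W-\Ws}_F^2\le\big(2\kappa^T+o(1)\big)\,\E\norm{\Ws}_F^2 .
\]
\end{thm}

The rank may grow arbitrarily slowly here. Thus $(2+\eps)rn$ entries give any fixed relative accuracy, even when some rows are not observed at all.

\section{From approximate to exact recovery}\label{sec:local}

Only a constant number of iterations of Algorithm \ref{alg:global} fit in polynomial time, so the remaining error must be removed by other means.

\subsection{Accuracy in spectral norm}

An estimate with small relative Frobenius error may still miss a few singular directions, or contain spurious ones. We use $\Omega_2$ to restore the former and $\Omega_3$ to remove the latter. Let $\norm Z_{\rm sdp}$ be the maximum of $\sum Z_{ij}\inner{a_i,b_j}$ over unit vectors $a_i,b_j$, which is a semidefinite program. For a small $\eta>0$, and with $C_1$ from Lemma \ref{lem:basic}, do the following.
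\begin{itemize}
\item Form $\widetilde W=\widehat W+p_2^{-1}\oper P_{\Omega_2}(\Ws-\widehat W)$.
\item Minimize $\norm{W'-\widetilde W}_{\rm sdp}$, up to an additive error $n$, over matrices with $\norm{W'}\le(1+\eta)n$ whose rows and columns have length at most $2C_1\sqrt{nr}$.
\item Return $M=n^{-2}\,W'\,(p_3^{-1}\oper P_{\Omega_3}\Ws)^\top W'$.
\end{itemize}

\begin{thm}\label{thm:spectral}
For every $\rho>0$ there are $T$ and $\eta$, depending only on $\eps$ and $\rho$, such that in the critical regime $\norm{M-\Ws}\le\rho n/2$ with probability at least $1-\eps/4-o(1)$.
\end{thm}

\subsection{Linear convergence on the core}

In this subsection all matrices are restricted to the rows and columns in the core. A factorization $\hat U\hat V^\top$ is \textit{balanced} if $\hat U^\top\hat U=\hat V^\top\hat V$. For a step $\Delta=(\Delta_U,\Delta_V)$, put
\[
W(\Delta)=\hat U\hat V^\top+\Delta_U\hat V^\top+\hat U\Delta_V^\top .
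\]
Given a radius $R$, and with $C_2$ from Lemma \ref{lem:gauge}, consider the convex constraints
\begin{equation}\label{eq:feas}
\begin{gathered}
\norm{W(\Delta)-\Ws}_{\oper C}\le2C_2\beta\lambda R,\qquad \norm\Delta_{2,1}\le2C_2R,\\
\norm{W(\Delta)-M}\le2\rho n,\qquad \norm{\Delta_U},\norm{\Delta_V}\le2C_2\rho\sqrt n,\\
\text{all rows of $\hat U+\Delta_U$ and $\hat V+\Delta_V$ have length at most $2C_1\sqrt r$.}
\end{gathered}
\end{equation}
They involve only observed entries of $\Ws$.

\begin{algorithm}[ht]
\caption{Tangent space refinement}\label{alg:local}
\begin{algorithmic}
\STATE \textbf{input:} $M$, the observations in the core, $r$, $\rho$, $\beta$
\STATE \textbf{initialize:} Find $M'$ with $\norm{M'-M}\le\rho n$ whose rows and columns have length at most $2C_1\sqrt{nr}$. Let $(\hat U,\hat V)$ be balanced factors of its best rank-$r$ approximation, and let $R=8C_1n\sqrt r$.
\REPEAT
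\STATE
\begin{tabular}{ll}
\textbf{estimate:} & find $\Delta$ satisfying \eqref{eq:feas}\\
\textbf{update:} & $(\hat U,\hat V)\leftarrow$ balanced factors of $(\hat U+\Delta_U)(\hat V+\Delta_V)^\top$\\
& $R\leftarrow R/2$
\end{tabular}
\UNTIL{$R$ is as small as required}
\STATE \textbf{output:} $\hat U\hat V^\top$
\end{algorithmic}
\end{algorithm}

\begin{thm}\label{thm:local}
There are $\rho,\beta>0$, depending only on $\eps$, such that in the critical regime the following holds with probability at least $1-\eps/4-o(1)$. For every $M$ with $\norm{M-\Ws}\le\rho n/2$ and every $t$, the first $t$ iterations of Algorithm \ref{alg:local} can be carried out in time polynomial in $n$ and $t$, and their output satisfies
\[
\norm{\hat U\hat V^\top-\Ws}_F\le Cn^2\,2^{-t}\quad\text{on the core}.
\]
\end{thm}

The statement is uniform in $M$. This allows us to reuse the samples from which $M$ was computed, which is necessary so close to the counting bound.

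\section{The sharp threshold}\label{sec:main}

Let $\oper E$ be the event that every row and every column contains at least $r$ observed entries. The following is our main result.

\begin{thm}\label{thm:main}
Let $\Ws=UV^\top$ have independent standard Gaussian factors, and let each entry be observed independently with probability $\lambda/n$.
\begin{enumerate}[(i)]
\item For every $\eps\in(0,1/2]$ there are constants $c_\eps,C_\eps>0$ and a randomized algorithm with the following property. Suppose that $1\le r\le c_\eps n$ and $\lambda\ge(2+\eps)r$. With probability at least $\Prob(\oper E)-\eps$, the algorithm, given $r$, $\lambda$, the observations and any $b\ge1$, returns a matrix within Frobenius distance $2^{-b}$ of $\Ws$ in time $(n+b)^{C_\eps}$. The same event works for all $b$.
\item On the event that $\oper E$ fails or $|\Omega|<r(2n-r)$, every estimator almost surely differs from $\Ws$.
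\end{enumerate}
\end{thm}

To locate the threshold, let $\lambda_0>r$ be the solution of $\lambda_0-r-r\log(\lambda_0/r)=\log n$, and put
\[
\lambda^\star=\max\{2r,\lambda_0\}.
\]

\begin{cor}\label{cor:threshold}
Let $r=o(n)$ and fix $\eps\in(0,1/2]$. If $\lambda\ge(1+\eps)\lambda^\star$, a polynomial-time algorithm recovers $\Ws$ to any accuracy with probability at least $1-\eps-o(1)$. If $\lambda\le(1-\eps)\lambda^\star$, every estimator recovers $\Ws$ with probability $o(1)$.
\end{cor}

We have $\lambda^\star=(1+o(1))\log n$ when $r=o(\log n)$. We have $\lambda^\star=2r$ precisely when $r\ge\log n/(1-\log2)\approx3.26\log n$.

\section{Conclusion}\label{sec:concl}

Noiseless completion of a Gaussian product of rank $o(n)$ has no gap, to leading order, between its statistical and computational thresholds. This proves that the sample size suggested by experiments with greedy methods is attainable.

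The result has limits. The exponent $C_\eps$ is very large, so the algorithm is not practical, and we report no experiments. We do not prove that IHT or its stochastic version reaches the threshold. Our first stage uses the nearly flat spectrum of $UV^\top$, and both stages need $r/n$ to be small. General spectra, ranks that are a large fraction of $n$, and an exponent independent of $\eps$ remain open.

\section{Proofs}\label{sec:proofs}

\subsection{Standard tools and consequences of the assumptions}

We use standard concentration and singular value bounds for Gaussian matrices \cite{Ver}, and four further facts. For a sample $\Omega$ of rate $p$, let $\Xi$ be the matrix with independent random signs on $\Omega$ and zeros elsewhere.

\begin{enumerate}[(F1)]
\item \textit{Symmetrization and contraction} \cite{LT}. For a bounded set $\oper Z$ of matrices and either sign,
\[
\E\sup_{Z\in\oper Z}\pm\big(\norm{\oper P_\Omega Z}_1-p\norm Z_1\big)\le2\,\E\sup_{Z\in\oper Z}\inner{\Xi,Z}.
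\]
If $\oper Z$ lies in the Frobenius unit ball, the supremum on the left is a convex $1$-Lipschitz function of the indicators of $\Omega$. Its variance is then at most $C$ by Talagrand's inequality \cite{Ver}.
\item \textit{Grothendieck's inequality} \cite{Ver}. $\norm Z_{\infty\to1}\le\norm Z_{\rm sdp}\le2\norm Z_{\infty\to1}$. The value of $\norm Z_{\rm sdp}$ is unchanged if vectors of length less than one are allowed.
\item \textit{Sparse random matrices} \cite{BvH}. If $\lambda=pn\ge\frac12\log n$, then $\E\norm\Xi^2\le C\lambda$. With probability $1-o(1)$, the indicator matrix of $\Omega$ is within $C\sqrt\lambda$ of its mean in spectral norm.
\item \textit{Sums of independent matrices} \cite{BrvH}. Let $S$ be a sum of independent centered $n\times n$ matrices of norm at most $R$. Put $\sigma^2=\max\{\norm{\E SS^\top},\norm{\E S^\top S}\}$ and $v^2=\sup_{\norm Z_F\le1}\E\inner{S,Z}^2$. Then
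\[
\E\norm S\le2\sigma+C\big(\sqrt{v\sigma}\log^{3/4}n+R^{1/3}\sigma^{2/3}\log^{2/3}n+R\log n\big).
\]
In particular, $\E\norm S\le C(\sigma+(v+R)\log^2n)$.
\end{enumerate}

\begin{lem}\label{lem:basic}
In the critical regime, the following hold with probability $1-o(1)$.
\begin{enumerate}
\end{enumerate}
\begin{enumerate}[(a)]
\item The singular values of $U$ and $V$, and of their restrictions to the core, are $(1+o(1))\sqrt n$. Also $\norm{w_v}_2\le C_1\sqrt r$ for all $v$, where $C_1$ is absolute, and $|\Ws_{ij}|\le C\sqrt{r\log n}$ for all $i,j$.
\item Fix $K\ge1$. For every unit vector $a$, clipping the entries of $Ua$ to $[-K,K]$ changes it by at most $\sqrt n/K$ in Euclidean norm. For every set $I$ of at least $3n/4$ rows, $\sigma_{\min}(U_I)\ge\sqrt n/2$. The same holds for $V$.
\item For all vertex sets $S,S'$, the number of adjacent pairs in $S\times S'$ is at most $p|S||S'|+C\sqrt{\lambda|S||S'|}$. At most $ne^{-\lambda/200}$ vertices lie outside the core.
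\item Every vertex $v$ has degree at most $C\lambda$, and $\sum_{u\sim v}\inner{w_u,a}^2\le C\lambda\norm a_2^2$ for all $a$. This part fails with probability at most $n^{-20}$.
\item For every $v\in\oper C$ and all $a$, we have $\sum_{u\sim v,\,u\in\oper C}|\inner{w_u,a}|\ge c\lambda\norm a_2$.
\end{enumerate}
\end{lem}

\begin{proof}
The first claim of (c) follows from (F3). Let $S_0$ be the set of vertices of degree less than $7\lambda/8$. Then $\E|S_0|\le2ne^{-\lambda/128}$, so $2|S_0|\le ne^{-\lambda/200}$ with probability $1-o(1)$. Delete $S_0$, and then repeatedly delete any vertex with at least $\lambda/8$ deleted neighbors. If $S_0\neq\emptyset$ and the deleted set reached size $2|S_0|$, it would span $|S_0|\lambda/8$ edges, contrary to the first claim. The surviving vertices belong to the core. This proves (c).

Parts (a) and (d) follow from Chernoff and Gaussian bounds, because $r\ge\frac18\log n$ and $\Omega$ is independent of $U,V$.

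For (b), let $f$ be a fixed $1$-Lipschitz function. Gaussian concentration and nets of size $e^{O(r)}=e^{o(n)}$ show that $\norm{f(Ua)}_2^2/n\to\E f(g)^2$ in probability, uniformly over unit $a$, where $g$ is standard normal. Apply this to $f(g)=(|g|-K)_+$, which has $\E f^2\le3/(16K^2)$. Then apply it to $f(g)=\min\{|g|,1\}$, which has $\E f^2>0.51$. Deleting $n/4$ rows lowers the latter sum of squares by at most $n/4$.

For (e), condition on $\Omega$ and choose $N=\lceil3\lambda/4\rceil\ge3r/2$ core neighbors of $v$. They form an $N\times r$ Gaussian matrix $X$. For fixed unit $a$, the volume of the $\ell_1$ ball gives $\Prob(\norm{Xa}_1\le tN)\le(3t)^N$. By (d), a net of size $(C/t)^r$ suffices to obtain $\norm{Xa}_1\ge tN/2$ for all unit $a$. The failure probability is at most $(C't^{1/3})^N\le n^{-2}$ for a small absolute $t$. Take a union bound over $v$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:global}}

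In this subsection $C$ may depend on $T$. Note that $\vartheta\to1/\alpha<1/2$ and $\ell^2\zeta\to0$.

Expand the recursion for $P_T$, but do not yet expand $\sy$. This writes $P_T$ as a combination of at most $C$ \textit{templates}, with coefficients of absolute value at most one. A template is a path of at most $C\ell$ edges $\sy$, together with at most $C$ chords that come from brackets. Expanding each $\sy$ turns it into a sum of diagrams, in which the marks are all the chords and an arbitrary subset of the path edges.

Call the central $\sy$ in any occurrence of $H_t\sy H_t^*$ a \textit{middle edge}. A template has at most $3^T$ middle edges. Since $H_t$ ends with $\sy^\ell$, each middle edge is flanked on both sides by $\ell$ path edges through vertices of degree two.

By induction, deleting the middle edges turns each term of $H_t$ into a tree. It turns each term of $P_t$ into two trees, one at each end. Identify the two ends of a template into a single \textit{root}. The resulting graph has cycle rank at most $3^T$, and each of its cycles contains a middle edge. Hence each cycle has at least $\ell$ edges.

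A diagram is \textit{anchored} if its marks and its two ends form two disjoint trees, one containing each end. Its \textit{shape} is the graph formed by the marks and the ends, up to order-preserving isomorphism. Define a bilinear form by setting $\inner{D,D'}_\circ=\vartheta^f$ if $D$ and $D'$ are anchored and have the same shape with $f$ marks, and $\inner{D,D'}_\circ=0$ otherwise. Let $\bar H_t$ and $\bar P_t$ be obtained from $H_t$ and $P_t$ by replacing every middle edge with $\sx$.

The theorem rests on three lemmas.

\begin{lem}\label{lem:moment}
For all $i,j$, we have $r^{-1}\E\big(\Ws_{ij}-Z(P_T)_{ij}\big)^2=\inner{\sx-\bar P_T,\sx-\bar P_T}_\circ+o(1)$.
\end{lem}

\begin{lem}\label{lem:recursion}
For all $t$, we have $\inner{\sx-\bar P_t,\sx-\bar P_t}_\circ=1-\mu_t^{-2}$.
\end{lem}

\begin{lem}\label{lem:color}
A randomized algorithm computes from the observations, in time $n^C$, a matrix $\widehat W$ with $\E\norm{\widehat W-Z(P_T)}_F^2=o(n^2r)$.
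\end{lem}

For large $n$ we have $1\le\mu_0\le2$. Since $0\le\mu-1/\mu\le2(\mu-1)$ for $\mu\ge1$, the recursion gives $0\le\mu_T-1\le(2\vartheta)^T$. Therefore $1-\mu_T^{-2}\le2\kappa^T+o(1)$. As $\E\norm\Ws_F^2=n^2r$, the lemmas imply Theorem \ref{thm:global}. We now prove them.

\begin{proof}[Proof of Lemma \ref{lem:moment}]
Consider $r^{-1}\E[Z(D)_{ij}Z(D')_{ij}]$ for two diagrams. Group the pairs $(\phi,\phi')$ in \eqref{eq:value} by the partial bijection $\pi$ that records which interior vertices of $D$ and $D'$ have the same image. Suppose that $\pi$ has size $k$. The number of pairs with this pattern, multiplied by the normalizations, is $(1-O(\ell^2/n))n^{-k}$.

The expectation of the product of the variables $s_e$ is zero unless $\pi$, extended to the ends, carries the marks of $D$ bijectively onto those of $D'$. In that case it equals $((1-p_1)/p_1)^f$, where $f$ is the number of marks of $D$.

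\textit{The Gaussian factor.} The two paths form a closed walk that visits $k$ vertices twice and its other vertices once. Let $\oper W$ be the expectation of the product of inner products along the walk. We claim that
\begin{equation}\label{eq:wick}
\oper W=r(r+2)^k\ \text{ if $\pi$ preserves order},\qquad 0\le\oper W\le3r(r+2)^{k-1}\ \text{ otherwise}.
\end{equation}
By Wick's formula, a vertex visited once can be contracted. A vertex visited twice can be replaced by the sum over the three pairings of its four incident edges. A closed loop with no repeated vertex contributes $r$.

Two of the three pairings leave a single closed walk. The third cuts the walk into two closed walks. If these share a vertex, they can again be traversed as one closed walk, and otherwise their expectations multiply. Induction on $k$ gives $0\le\oper W\le r(r+2)^k$ for every such walk.

If $\pi$ does not preserve order, two repeated vertices occur in the cyclic order $a,b,a,b$. Then no pairing at $a$ disconnects the walk, which gives the second bound. If $\pi$ preserves order, integrate the repeated vertices from left to right, using $\E\norm w_2^2\inner{w,z}^2=(r+2)\norm z_2^2$ and $\E\norm w_2^4=r(r+2)$. This proves \eqref{eq:wick}.

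It follows that the triple $(D,D',\pi)$ contributes a nonnegative amount that is at most $\zeta^{k-f}\vartheta^f$.

\textit{Counting the triples.} Fix two templates. A contributing triple is determined by a subgraph $\oper K$ of the first template and its embedding in the second. The vertices of $\oper K$ are the root and the $k$ shared vertices, and its edges are the $f$ marks. If $\oper K$ has cycle rank $g$ and has $d$ components that avoid the root, then $k-f=d-g$.

A template is a subdivision of a multigraph with at most $C$ edges. It therefore has at most $C(f'+1)^C$ connected subgraphs that contain a given vertex and have $f'$ edges. Once the image of that vertex is fixed, such a subgraph has at most $C$ embeddings in the other template. Indeed, a choice arises only at the starting vertex and at the boundedly many branch vertices of the target.

Consequently, the sum of $\vartheta^{f'/2}$ over all choices of an embedded component is at most $C$ for the root component. It is at most $C\ell^2$ for any other component. We use this in three cases.
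\begin{itemize}
\item If $g\ge1$, then $f\ge\ell$, and so $\zeta^{-g}\vartheta^{f/2}\le\zeta^{-3^T}2^{-\ell/2}\le\zeta$. These triples contribute at most $C\zeta\sum_{d\ge0}(C\ell^2\zeta)^d=o(1)$.
\item The triples with $g=0$ and $d\ge1$ contribute at most $C\sum_{d\ge1}(C\ell^2\zeta)^d=o(1)$.
\item If $g=d=0$, both diagrams are anchored, and the shared vertices are exactly the interior endpoints of marks. These triples contribute at most $C$ in total.
\end{itemize}

In the last case, the triples that do not preserve order contribute at most $C/r$, by \eqref{eq:wick}. If a middle edge of either diagram is marked, it is connected to the root by marks, so $f\ge\ell$. Such triples contribute at most $C2^{-\ell/2}$. Every remaining triple corresponds to a pair of diagrams from $\bar P_T$ with the same shape, and contributes $(1-O(\ell^2/n))\vartheta^f$.

This proves that $r^{-1}\E Z(P_T)_{ij}^2=\inner{\bar P_T,\bar P_T}_\circ+o(1)$. In the terms that involve $\sx$, only $k=f=0$ is possible, and the same conclusion is immediate.
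\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:recursion}]
Call a diagram \textit{left-anchored} if its marks and its first vertex form a tree. Its shape is that tree with its vertex order. Let $\oper H$ be the inner product space in which these shapes are an orthogonal basis, a shape with $f$ edges having squared norm $\vartheta^f$. Let $o$ be the one-vertex shape.

Map each left-anchored diagram to its shape and every other diagram to zero. Let $h_t$ be the image of $\bar H_t$. We show by induction that
\begin{equation}\label{eq:ht}
\inner{h_t,o}=1,\qquad\norm{h_t}^2=\mu_t .
\end{equation}
For $t=0$, a term of $\sy^\ell$ is left-anchored exactly when its marks form an initial segment of the path. This gives \eqref{eq:ht}.

A diagram $D_1\sx D_2^*$ is anchored exactly when $D_1$ and $D_2$ are left-anchored. Its shape is then equivalent to the pair of their shapes. Hence \eqref{eq:ht} implies
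\begin{equation}\label{eq:res}
\inner{\sx-\bar P_t,\sx-\bar P_t}_\circ=\norm{o\otimes o-\mu_t^{-2}h_t\otimes h_t}^2=1-\mu_t^{-2}.
\end{equation}

Now write $\bar H_{t+1}=\sx\bar H_t+[\sx-\bar P_t]\bar H_t$. A diagram $\sx D$ is left-anchored exactly when $D$ has no marks, so the first term maps to $o$.

A diagram $[D']D$ is left-anchored exactly when $D'$ is anchored and $D$ is left-anchored. Its shape determines the shapes of $D'$ and $D$, and conversely. Indeed, the added mark is the one that joins the first vertex to its last neighbor. The image of the second term is therefore orthogonal to $o$. By \eqref{eq:res}, its squared norm is $\vartheta(1-\mu_t^{-2})\mu_t=\mu_{t+1}-1$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:color}]
Fix $i,j$ and a template with $m\le C\log n$ interior vertices. Its value is a sum over $\phi$ of products of observed quantities. Color the $2n$ vertices independently and uniformly with $m$ colors. Keep only the maps whose interior images have distinct colors and avoid $i,j$, and multiply the sum by $m^m/m!\le e^m$. This is an unbiased estimate of the value.

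The template is built from $\sy$ by concatenations and brackets. For each subexpression, tabulate the sum for given images of its two ends and a given set of interior colors. A bracket multiplies the table by $s_e$. A concatenation sums over the image of the junction and over the ways to split the remaining colors. One estimate thus takes time $3^mn^{O(1)}$.

By the proof of Lemma \ref{lem:moment}, the expected product of any two summands is nonnegative, and these expectations add up to at most $Cr$. So one estimate has second moment at most $Ce^{2m}r$. Averaging $\lceil ne^{2m}\rceil$ independent estimates gives mean squared error at most $Cr/n$ for each entry and template.
\end{proof}

\subsection{Proof of Theorem \ref{thm:spectral}}

Put $N=\widetilde W-\Ws$ and condition on $U,V,\widehat W$. The entries of $N$ are independent and centered, and $\E\norm N_F^2\le\norm{\widehat W-\Ws}_F^2/p_2$. Apply symmetrization and contraction to the rows $N_i$, with independent signs $\varsigma_i$. This gives
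\[
\E\norm N_{\infty\to1}\le\max_{z\in\{\pm1\}^n}\sum_i\E|\inner{N_i,z}|+2\,\E\Big\|\sum_i\varsigma_iN_i\Big\|_1\le3\big(n\,\E\norm N_F^2\big)^{1/2}.
\]
By Theorem \ref{thm:global}, the unconditional expectation is at most $C_\eps(\kappa^{T/2}+o(1))n^2$.

On the event of Lemma \ref{lem:basic}(a), $\Ws$ is feasible in the problem that defines $W'$. Then (F2) gives $\norm{W'-\Ws}_{\infty\to1}\le4\norm N_{\infty\to1}+n$. By Markov's inequality, we can choose $T=T(\eps,\eta)$ so that
\[
\norm{W'-\Ws}_{\infty\to1}\le\eta^3n^2
\]
with probability at least $1-\eps/4-o(1)$.

Let $a$ be a unit vector, and clip $Ua$ and $Va$ at the level $1/\eta$. Since $\norm{W'-\Ws}\le3n$, Lemma \ref{lem:basic}(b) gives $|a^\top U^\top(W'-\Ws)Va|\le C\eta n^2$. Hence $a^\top U^\top W'Va\ge(1-C\eta)n^2$. Expanding the square and using $\norm{W'}\le(1+\eta)n$, we get
\[
\norm{W'Va/n-Ua}_2^2\le C\eta n,\qquad\norm{W'^\top Ua/n-Va}_2^2\le C\eta n .
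\]
The expectation of $M$ over $\Omega_3$ is $(W'V/n)(W'^\top U/n)^\top$. It is therefore within $C\sqrt\eta\,n$ of $\Ws$.

The fluctuation of $M$ is
\[
S=n^{-2}\sum_{i,j}\big(\mathbf 1\{(i,j)\in\Omega_3\}/p_3-1\big)\,\Ws_{ij}\;W'e_je_i^\top W' .
\]
The rows and columns of both $W'$ and $\Ws$ have squared length at most $Cnr$. Thus the parameters in (F4) satisfy
\begin{gather*}
\sigma^2\le\frac{C(nr)^2\norm{W'}^2}{p_3n^4}\le\frac{Cnr}{\eps},\qquad
v^2\le\frac{C\max|\Ws_{ij}|^2}{p_3}\le\frac{Cn\log n}{\eps},\\
R\le\frac{Cnr\max|\Ws_{ij}|}{p_3n^2}\le\frac{C\sqrt{r\log n}}{\eps}.
\end{gather*}
So $\E\norm S=o(n)$. Taking $\eta$ to be a small multiple of $\rho^2$ finishes the proof. \qed

\subsection{Proof of Theorem \ref{thm:local}}

We need three lemmas. The first bounds the linear part of the residual from below, and the second bounds its quadratic part from above. Both concern the critical regime.

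\begin{lem}\label{lem:tangent}
There is $L=L(\eps)$ such that, with probability at least $1-\eps/4-o(1)$, every pair $x$ indexed by the core satisfies
\[
\min_G\norm{x-x^G_{\oper C}}_{2,1}\le\frac L\lambda\norm{Jx}_{\oper C}.
\]
\end{lem}

\begin{lem}\label{lem:bilinear}
For every $\beta>0$ there is $\rho'>0$ such that the following holds with probability $1-o(1)$. If $A,B\in\R^{n\times r}$ have spectral norm at most $\rho'\sqrt n$ and rows of length at most $5C_1\sqrt r$, then
\[
\norm{\oper P_\Omega(AB^\top)}_1\le\beta\lambda\norm{(A,B)}_{2,1}.
\]
\end{lem}

For the rest of this subsection, all matrices are restricted to the core, Lemma \ref{lem:basic} is assumed to hold, and $\rho$ is below a small absolute constant. Call $(\hat U,\hat V)$ \textit{admissible} if it is balanced, its rows have length at most $3C_1\sqrt r$, and $\norm{\hat U\hat V^\top-\Ws}\le4\rho n$. The singular values of admissible factors are $(1+O(\rho))\sqrt n$. Define
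\[
\err(\hat U,\hat V)=\min\big\{\norm{(\hat U-UG,\hat V-VG^{-\top})}_{2,1}:\ \norm G,\norm{G^{-1}}\le2\big\}.
\]

\begin{lem}\label{lem:gauge}
There is an absolute constant $C_2$ with the following property. For every admissible pair there is a matrix $G$, with singular values $1+O(\rho)$, such that $\Delta^\star=(UG-\hat U,VG^{-\top}-\hat V)$ satisfies
\[
\norm{\Delta^\star_U},\norm{\Delta^\star_V}\le C_2\rho\sqrt n,\qquad\norm{\Delta^\star}_{2,1}\le C_2\err(\hat U,\hat V).
\]
\end{lem}

We will repeatedly use the following consequence of Lemma \ref{lem:basic}(a,b). If $|I|\ge3n/4$, then for all $A$ and $F$,
\begin{equation}\label{eq:trim}
\norm{U_I^+A_I}\le\frac{2\norm A}{\sqrt n},\qquad
\norm{U_I^+A_I}_F\le2\max_{i\in I}\norm{A_i}_2,\qquad
\norm{UF}_{2,1},\norm{VF}_{2,1}\le2n\norm F_F .
\end{equation}
Note also that all but $n/10$ rows of any $A$ have length at most $10\norm A_{2,1}/n$.

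\begin{proof}[Proof of Theorem \ref{thm:local}]
Choose $\beta$ so that $L\beta$ is a small absolute constant. Take $\rho'$ from Lemma \ref{lem:bilinear}, and then a small $\rho\le\rho'/(4C_2)$. We show by induction that the current pair is admissible and that $\err(\hat U,\hat V)\le R$.

\textit{Initialization.} The matrix $\Ws$ satisfies the constraints on $M'$ with slack. Any solution is within $2\rho n$ of $\Ws$, so its best rank-$r$ approximation is within $4\rho n$. Truncating the singular value decomposition does not lengthen rows or columns. Hence the balanced factors have rows of length at most $3C_1\sqrt r$. Taking $G=I$ gives $\err\le8C_1n\sqrt r$.

\textit{Feasibility.} Take $G$ and $\Delta^\star$ from Lemma \ref{lem:gauge}. Then $W(\Delta^\star)=\Ws-\Delta^\star_U\Delta_V^{\star\top}$. By Lemma \ref{lem:bilinear}, $\Delta^\star$ satisfies each constraint in \eqref{eq:feas} with a constant factor to spare. So the feasible set contains a ball of radius $c_\eps\min\{R,1\}n^{-C}$. The ellipsoid method \cite{GLS} finds a feasible point in time polynomial in $n$ and $|\log R|$.

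\textit{Admissibility.} Let $\Delta$ be feasible, and put $U'=\hat U+\Delta_U$ and $V'=\hat V+\Delta_V$. Then
\[
\norm{U'V'^\top-\Ws}\le(2.5\rho+4C_2^2\rho^2)n\le4\rho n .
\]
The new balanced pair is $(U'H,V'H^{-\top})$ for some $H$. Both $U'$ and $U'H$ have singular values $(1+O(\rho))\sqrt n$, so those of $H$ are $1+O(\rho)$. The new pair is therefore admissible.

\textit{Contraction.} Put $x=(A,B)=(U'G^{-1}-U,\,V'G^\top-V)$. Then $\norm x_{2,1}\le4C_2R$. Both $A$ and $B$ have norm at most $4C_2\rho\sqrt n$ and rows of length at most $4C_1\sqrt r$. Moreover,
\[
Jx=\big(W(\Delta)-\Ws\big)+\Delta_U\Delta_V^\top-AB^\top .
\]
By \eqref{eq:feas} and Lemma \ref{lem:bilinear}, $\norm{Jx}_{\oper C}\le C\beta\lambda R$. Lemma \ref{lem:tangent} then gives $F_0$ with $\norm{x-x^{F_0}}_{2,1}\le CL\beta R$.

Choose a set $I$ of at least $3n/4$ rows on which both $\norm{A_i}_2\le CR/n$ and $\norm{(A-UF_0)_i}_2\le CL\beta R/n$. Let $F=U_I^+A_I$. By \eqref{eq:trim},
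\[
\norm F\le C\rho,\qquad\norm F_F\le CR/n,\qquad\norm{x-x^F}_{2,1}\le CL\beta R .
\]
Since $(I+F)^{-1}=I-F+F^2(I+F)^{-1}$, we obtain
\[
\big\|\big(U+A-U(I+F),\ V+B-V(I+F)^{-\top}\big)\big\|_{2,1}\le C(L\beta+\rho)R .
\]
Use the matrix $(I+F)GH$ in the definition of $\err$. The new pair has error at most $C(L\beta+\rho)R\le R/2$, which completes the induction.

Finally, $\norm{\hat U\hat V^\top-\Ws}_F\le C\sqrt n\,\err(\hat U,\hat V)$ for admissible pairs. This gives the stated rate.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gauge}]
Let $G_0$ attain $E=\err(\hat U,\hat V)$. Let $I$ be the set of rows of $\hat U-UG_0$ of length at most $10E/n$, and put $G=U_I^+\hat U_I$. By \eqref{eq:trim}, $\norm{G-G_0}_F\le20E/n$.

Multiplying $\hat U\hat V^\top-\Ws$ on the right by $(\hat V^+)^\top$ shows that $\norm{\hat U-UG_1}\le C\rho\sqrt n$ for some $G_1$. By \eqref{eq:trim}, $\norm{G-G_1}\le C\rho$. Hence $\norm{\Delta_U^\star}\le C\rho\sqrt n$, and $G$ has singular values $1+O(\rho)$. The identity
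\[
UG\,\Delta_V^{\star\top}=\Ws-\hat U\hat V^\top-\Delta_U^\star\hat V^\top
\]
gives the bound on $\norm{\Delta_V^\star}$. Lastly, $\norm{G^{-1}-G_0^{-1}}_F\le CE/n$, so \eqref{eq:trim} gives $\norm{\Delta^\star}_{2,1}\le CE$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:tangent}}

Let $J_a:\R^{2nr}\to\R^{\Omega_a}$ be the map $J$ followed by restriction to $\Omega_a$. We first show that $J_1$ has few small singular values. This is where $\alpha>2$ is used. We then show that a pair with a small residual cannot concentrate on few vertices. These two facts leave a set of possible counterexamples small enough to be ruled out by $\Omega_2$.

\begin{lem}\label{lem:cavity}
Fix $t>0$ and let $\Gamma=\big(I+J_1^\top J_1/(t^2r)\big)^{-1}$. Then
\[
\frac{\E\tr\Gamma}{2nr}\le\frac{t^2}{\alpha-2}+o(1).
\]
\end{lem}

\begin{proof}
Denote the left side by $\chi$. By symmetry, each diagonal $r\times r$ block of $\Gamma$ has expected trace $r\chi$. Given $U,V,\Omega_1$, the matrix $\Gamma$ is the posterior covariance of a standard Gaussian $x$ observed through $J_1x+t\sqrt r\,\xi$, with $\xi$ standard Gaussian. Thus $r\chi$ is at most the mean squared error of any estimator of $x_i$, where $i$ is a fixed row.

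Let $S$ be the set of neighbors of $i$ in $\Omega_1$. Let $\Gamma'$ and $\tilde x$ be the posterior covariance and the error of the posterior mean when the observations in row $i$ are removed. For columns $j,j'$, put $\Sigma_{jj'}=r^{-1}\tr\Gamma'_{jj'}$. Then $0\preceq\Sigma\preceq I$, and $(\Gamma',V)$ is independent of $(S,w_i)$. The matrix $\Gamma'-\Gamma$ lies between $0$ and $I$ and has rank at most $|S|$. Hence $\E\tr\Sigma\le n\chi+\alpha$.

After subtracting these posterior means, the observations in row $i$ become
\[
\inner{w_j,x_i}+\inner{w_i,\tilde x_j}+t\sqrt r\,\xi_{ij},\qquad j\in S .
\]
Estimate $x_i$ from them by least squares. Averaged over $x$, $\xi$ and $w_i$, the squared error is
\begin{equation}\label{eq:ls}
r\tr\big[Q(\Sigma_{SS}+t^2I)\big],\qquad Q=V_S(V_S^\top V_S)^{-2}V_S^\top .
\end{equation}

We claim that, with probability $1-o(1)$,
\begin{equation}\label{eq:Q}
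\norm Q_F\le\frac C{\sqrt r},\qquad\max_{j\in S}Q_{jj}\le\frac{1+o(1)}{\alpha(\alpha-1)r}.
\end{equation}
Indeed, $|S|=(\alpha+o(1))r$, and $V_S^\top V_S$ and all the matrices $H_j=V_S^\top V_S-w_jw_j^\top$ have spectrum in $[cr,Cr]$. This gives the first bound. By the Sherman--Morrison formula,
\[
Q_{jj}=\frac{w_j^\top H_j^{-2}w_j}{(1+w_j^\top H_j^{-1}w_j)^2}.
\]
The Hanson--Wright inequality and interlacing give $w_j^\top H_j^{-m}w_j=(1+o(1))\tr(V_S^\top V_S)^{-m}$ for $m=1,2$, uniformly in $j$. So all the $Q_{jj}$ agree up to a factor $1+o(1)$. Their sum is $\tr(V_S^\top V_S)^{-1}$, which tends to $1/(\alpha-1)$ by the Marchenko--Pastur law. This proves \eqref{eq:Q}.

Use least squares when \eqref{eq:Q} holds, and the estimate zero otherwise. By independence,
\[
\E\sum_{j\in S}(\Sigma_{jj}+t^2)\le\alpha r(\chi+t^2+o(1)),\qquad
\E\sum_{j\ne j'\in S}\Sigma_{jj'}^2\le p_1^2n .
\]
The off-diagonal part of the trace in \eqref{eq:ls} therefore contributes at most $Cp_1\sqrt{n/r}=o(1)$. We conclude that $\chi\le(\chi+t^2)/(\alpha-1)+o(1)$. Rearranging proves the lemma.
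\end{proof}

\begin{lem}\label{lem:spread}
On the event of Lemma \ref{lem:basic}, every $x$ indexed by the core and every $S\subseteq\oper C$ satisfy
\[
\norm{x_S}_{2,1}\le\frac C\lambda\norm{Jx}_{\oper C}+C\Big(\frac{|S|}n+\frac1{\sqrt\lambda}\Big)^{1/2}\norm x_{2,1}.
\]
\end{lem}

\begin{proof}
Order the core by decreasing $\norm{x_v}_2$. We may assume that $S$ is an initial segment. Let $b_v$ be the number of neighbors of $v$ that lie in $S$ and precede $v$.

For a core edge $uv$ whose earlier endpoint $u$ is in $S$, use $|(Jx)_{uv}|\ge|\inner{x_u,w_v}|-|\inner{x_v,w_u}|$. Summing over these edges gives
\begin{align*}
\norm{Jx}_{\oper C}&\ge\sum_{u\in S}\ \sum_{v\sim u,\,v\in\oper C}|\inner{x_u,w_v}|-2\sum_{v\in\oper C}\ \sum_{u\sim v,\,u\in S,\,u<v}|\inner{x_v,w_u}|\\
&\ge c\lambda\norm{x_S}_{2,1}-C\sum_v\sqrt{b_v\lambda}\,\norm{x_v}_2 ,
\end{align*}
where the last step uses Lemma \ref{lem:basic}(d,e).

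Put $\gamma=|S|/n+C/\sqrt\lambda$. For every initial segment $S'$, Lemma \ref{lem:basic}(c) applied to $S\cap S'$ and $S'$ gives $\sum_{v\in S'}b_v\le\gamma\lambda|S'|$. Summation by parts yields $\sum_vb_v\norm{x_v}_2\le\gamma\lambda\norm x_{2,1}$. By Cauchy--Schwarz, $\sum_v\sqrt{b_v\lambda}\norm{x_v}_2\le\sqrt\gamma\,\lambda\norm x_{2,1}$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tangent}]
Let $t=t(\eps)$ be small and put $L=t^{-4}$. Suppose that Lemma \ref{lem:basic} holds and that the conclusion fails. After subtracting some $x^G$ and rescaling, we have a pair $x$ with
\begin{equation}\label{eq:counter}
\norm x_{2,1}=\min_G\norm{x-x^G_{\oper C}}_{2,1}=n,\qquad\norm{Jx}_{\oper C}\le t^4\lambda n .
\end{equation}
Extend $x$ by zero outside the core. For large $n$, Lemma \ref{lem:spread} gives
\begin{equation}\label{eq:spread}
\norm{x_S}_{2,1}\le C_0n\big(t^4+\sqrt{|S|/n}\big)\quad\text{for all vertex sets }S .
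\end{equation}
The set $S$ of core vertices with a neighbor outside the core has size at most $C\lambda ne^{-\lambda/200}=o(n)$. The edges that leave the core add at most $C\lambda\norm{x_S}_{2,1}$ to the residual. After enlarging the absolute constant $C_0$, we get
\begin{equation}\label{eq:smallres}
\norm{\oper P_\Omega Jx}_1\le C_0t^4rn .
\end{equation}
We derive incompatible bounds on $\norm{Jx}_1$, the sum over all $n^2$ entries.

\textit{Lower bound.} Let $S=\{v:\norm{x_v}_2>K\}$, so that $|S|\le n/K$. For a large absolute $K$ and small $t$, \eqref{eq:spread} gives $K|S|\le\norm{x_S}_{2,1}\le n/256$.

Let $I$ and $I'$ be the rows and columns in $\oper C\setminus S$, and let $Z$ be the $I\times I'$ submatrix of $Jx$. Write $x=(A,B)$ and put $G=U_I^+A_I$. Since $\norm{A_I}_F^2\le Kn$, we have $\norm G_F\le2\sqrt K$. Hence $\norm{x^G_S}_{2,1}\le4\sqrt{K|S|n}\le n/4$. By the minimality in \eqref{eq:counter}, the pair $x'=(A',B')=x-x^G$ satisfies $\norm{x'_{\oper C\setminus S}}_{2,1}\ge n/2$. The columns of $A'_I$ are orthogonal to those of $U_I$, so
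\[
\norm Z_F^2=\norm{A'_IV_{I'}^\top}_F^2+\norm{U_IB_{I'}'^\top}_F^2\ge\frac n4\sum_{v\in\oper C\setminus S}\norm{x'_v}_2^2\ge\frac{n^2}{32}.
\]

Apply Lemma \ref{lem:basic}(b) at a level $K'$ to the rows of $A_IV_{I'}^\top$ and the columns of $U_IB_{I'}^\top$. This writes $Z=Z_1+Z_2$, where the entries of $Z_1$ are at most $2KK'$ in absolute value and $\norm{Z_2}_F\le2Kn/K'$. For $K'=24K$ we have $\norm{Z_2}_F\le\norm Z_F/2$. Then $\norm Z_F^2\le2KK'\norm Z_1+\norm Z_F^2/2$, and so
\begin{equation}\label{eq:lower}
\norm{Jx}_1\ge cn^2
\end{equation}
with $c$ absolute.

\textit{Upper bound.} Let $\oper X$ be the set of all pairs $z$ that satisfy $\norm z_{2,1}\le n$, condition \eqref{eq:spread}, and $\norm{J_1z}_1\le C_0t^4rn$. This set contains $0$ and $x$, and it depends only on $U,V,\Omega_1$. By (F1),
\begin{equation}\label{eq:sym}
\E\sup_{z\in\oper X}\big(p_2\norm{Jz}_1-\norm{J_2z}_1\big)\le2\,\E\sup_{z\in\oper X}\inner{g,z},\qquad g=J_2^\top\varsigma,
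\end{equation}
where $\varsigma$ is a vector of independent signs on $\Omega_2$.

The last supremum is at most $n^2\max_v\norm{w_v}_2$. So the event that Lemma \ref{lem:basic}(d) fails contributes $o(1)$, and we restrict the expectations below to its complement. There, for $a=1,2$ and any $y$,
\[
\norm{J_a}\le C\sqrt r,\qquad\max_v\norm{(J_a^\top y)_v}_2\le Cr\norm y_\infty .
\]

Write $g=\Gamma g+J_1^\top y$ with $y=J_1\Gamma g/(t^2r)$. The map $\varsigma\mapsto y$ has norm at most $C/t$, so $\E_\varsigma y_e^4\le Ct^{-4}$. Obtain $y'$ from $y$ by setting to zero the entries that exceed $t^{-3}$ in absolute value. Then $\E_\varsigma(y_e-y_e')^2\le Ct^2$. Put
\[
h=g-J_1^\top y'=\Gamma g+J_1^\top(y-y').
\]
Since $\E_\varsigma\norm{\Gamma g}_2^2\le Cr\tr\Gamma$, Lemma \ref{lem:cavity} gives $\E\norm h_2^2\le C_\eps t^2r^2n$. Also $\max_v\norm{h_v}_2\le Crt^{-3}$.

The set $S(u)=\{v:\norm{h_v}_2>u\}$ has size at most $\norm h_2^2/u^2$. For $z\in\oper X$, it follows that
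\begin{align*}
\inner{g,z}&\le t^{-3}\norm{J_1z}_1+\int_0^{Crt^{-3}}\norm{z_{S(u)}}_{2,1}\,du\\
&\le C_0trn+trn+C_0n\int_{tr}^{Crt^{-3}}\Big(t^4+\frac{\norm h_2}{u\sqrt n}\Big)du .
\end{align*}
So the right side of \eqref{eq:sym} is at most $C_\eps t\log(1/t)\,rn$. Apply Markov's inequality and then \eqref{eq:smallres}. Outside an event of probability $\eps/4$, we obtain
\[
\norm{Jx}_1\le C_\eps\,t\log(1/t)\,n^2 .
\]
For $t$ small enough in terms of $\eps$, this contradicts \eqref{eq:lower}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:bilinear}}

By rescaling, we may assume that all rows have length at most $\sqrt r$. Facts (F1) and (F3), applied to the nuclear norm ball, show that with probability $1-o(1)$,
\begin{equation}\label{eq:nuc}
\norm{\oper P_\Omega Z}_1\le p\norm Z_1+C\sqrt\lambda\,\norm Z_*\quad\text{for all }Z .
\end{equation}

We need a better bound for factors with few nonzero rows. We claim that for each $\delta>0$ there is $\gamma>0$ such that, with probability $1-o(1)$,
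\begin{equation}\label{eq:few}
\norm{\oper P_\Omega(AB^\top)}_1\le p\norm{AB^\top}_1+5\delta\sqrt\lambda\,kr
\end{equation}
whenever $A$ and $B$ each have at most $k\le\gamma n$ nonzero rows, all of length at most $\sqrt r$.

The matrices $AB^\top/(kr)$ lie in the Frobenius unit ball. Let $Y$ be the maximum of $y^\top\Xi z/k$ over $1\le k\le\gamma n$ and over $y,z\in\{0,\pm1\}^n$ with at most $k$ nonzero entries each. By (F1) and (F2), it suffices to show that $\E Y\le(\delta+o(1))\sqrt\lambda$.

For a given $k$, there are at most $e^{2k\Lambda}$ pairs $(y,z)$, where $\Lambda=\log(2en/k)$. Put $\theta=4\Lambda/(\delta\sqrt\lambda)$, which is at most $\Lambda/2$ for large $n$. If $\gamma$ is small, then
\[
\log\E e^{\theta y^\top\Xi z}\le k^2p\,\theta^2e^\theta\le32e\,k\,\delta^{-2}\Lambda^2e^{-\Lambda/2}\le k\Lambda .
\]
Hence $\Prob(y^\top\Xi z>\delta k\sqrt\lambda)\le e^{-3k\Lambda}$. A union bound gives $\Prob(Y>\delta\sqrt\lambda)\le\sum_k(k/2en)^k=o(1)$. Since $Y\le\norm\Xi$, (F3) and Cauchy--Schwarz prove the claim.

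Now take $A,B$ as in the lemma, and let $E=\norm{(A,B)}_{2,1}$. Write $A=A_1+A_2$, where $A_1$ keeps the rows of length at most $\tau\sqrt r$. Split $B$ in the same way. Then
\[
AB^\top=A_1B^\top+A_2B_1^\top+A_2B_2^\top .
\]
Each of the three terms $Z$ satisfies $p\norm Z_1\le p\sqrt n\,\norm A\,E\le\rho'\lambda E$.

We have $\norm{A_1}_F^2,\norm{B_1}_F^2\le\tau\sqrt r\,E$ and $\norm A_F^2,\norm B_F^2\le\sqrt r\,E$. So the first two terms have nuclear norm at most $\sqrt{\tau r}\,E$.

The matrices $A_2$ and $B_2$ have at most $\min\{(\rho'/\tau)^2n,\ E/(\tau\sqrt r)\}$ nonzero rows each. If $(\rho'/\tau)^2\le\gamma$, then \eqref{eq:nuc} and \eqref{eq:few} give
\[
\norm{\oper P_\Omega(AB^\top)}_1\le\big(3\rho'+C\sqrt\tau+5\delta/\tau\big)\lambda E .
\]
Choose $\tau$, then $\delta$, then $\rho'$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of part (i)]
We describe one algorithm, depending only on $\eps$, that succeeds with probability at least $\Prob(\oper E)-\eps/2-o(1)$ along every sequence with $r/n\to0$. This implies the existence of $c_\eps$, since otherwise the counterexamples would form such a sequence. By passing to subsequences, we may treat the cases below separately. Write $r_0$ for the given rank.

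\textit{Reduction to the critical regime.} If $\lambda<\frac12\log n$, some row is empty with probability $1-o(1)$, and there is nothing to prove. If $\lambda$ exceeds $\max\{(2+\eps)r_0,\log^2n\}$, thin the sample until $\lambda$ equals this value. Now $\lambda=o(n)$.

Let $r=\lfloor\lambda/(2+\eps)\rfloor\ge r_0$. Generate an independent Gaussian product of rank $r-r_0$ and add its entries to the observations. The result is an instance of rank $r$ in the critical regime. By Theorems \ref{thm:spectral} and \ref{thm:local}, with probability at least $1-\eps/2-o(1)$ we recover it on the core to any accuracy. Subtracting the added matrix gives $\Ws$ on the core.

If $\lambda\ge\log^2n$, the core contains every vertex by Lemma \ref{lem:basic}(c), and we are done. So assume that $\lambda<\log^2n$, in which case no thinning took place.

\textit{The vertices outside the core.} Declare the core solved. Repeatedly declare solved any vertex with at least $r_0$ solved neighbors. We show that on $\oper E$, apart from an event of probability $o(1)$, every vertex becomes solved.

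Let $q=\Prob(\Bin(n,p)<r_0)$. If $q\ge(\log n)/n$, then $\Prob(\oper E)\le(1-q)^n=o(1)$. So assume that $q<(\log n)/n$.

Call a vertex \textit{light} if its degree is at most $r_0+2$. Each binomial probability is at most $2\lambda$ times the preceding one, so $\Prob(\Bin(n-2,p)\le r_0+2)\le C\lambda^3q$. The expected number of pairs of light vertices at distance at most two is thus at most $Cn\lambda^2(\lambda^3q)^2=o(1)$.

Also, with probability $1-o(1)$, no set of $1\le k\le n^{399/400}$ vertices spans $3k/2$ or more edges. Indeed, the union bound is $\sum_k(C\lambda^{3/2}\sqrt{k/n})^k=o(1)$.

Let $S$ be the set of vertices that are never solved. By Lemma \ref{lem:basic}(c), $|S|\le n^{399/400}$. A vertex of $S$ that is not light has at least four neighbors in $S$, and at most one of them is light. These vertices would therefore induce a graph of minimum degree at least three, so there are none. On $\oper E$, a light vertex of $S$ has a neighbor in $S$, which would then also be light. This is impossible, so $S$ is empty.

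\textit{Computing the remaining factors.} Suppose that the estimate on the core has a small error $\delta$. Take balanced factors of its best rank-$r_0$ approximation. As in the proof of Lemma \ref{lem:gauge}, they are within $C\delta$ of $(UG,VG^{-\top})$ for some $G$ with $\norm G,\norm{G^{-1}}\le2$.

Process the other vertices in the order in which they were declared solved. Compute each one from $r_0$ of its solved neighbors, chosen as a function of $\Omega$ alone, by solving a square linear system. The exact matrices of these systems are Gaussian, up to multiplication by $G$ or $G^{-\top}$. With probability $1-o(1)$, all their singular values are at least $n^{-2}$. Each step then multiplies the error by at most $n^C$, and there are at most $2n$ steps. Hence $C(b+n\log n)$ iterations of Algorithm \ref{alg:local} give final error at most $2^{-b}$.
\end{proof}

\begin{proof}[Proof of part (ii)]
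Condition on $\Omega$ and on any randomness of the estimator. Suppose that row $i$ has fewer than $r$ observations. Given $V$ and all the observations, $w_i$ is Gaussian on an affine space of positive dimension. So the $i$-th row of $\Ws$ has no atoms under this conditional law. Columns are treated in the same way.

Now suppose that $|\Omega|<r(2n-r)$. The law of $\Ws$ is absolutely continuous on the manifold of rank-$r$ matrices. Outside a null set, the analytic map $\oper P_\Omega$ on this manifold has locally constant rank, smaller than the dimension. The matrices that the estimator recovers form a measurable set that meets each fiber of $\oper P_\Omega$ at most once. By the constant rank theorem and Fubini's theorem, this set is null.
\end{proof}

\subsection{Proof of Corollary \ref{cor:threshold}}

The function $h(\lambda)=\lambda-r-r\log(\lambda/r)$ is convex and increasing on $[r,\infty)$, with $h(r)=0$ and $h(\lambda_0)=\log n$. If $\lambda\ge(1+\eps)\lambda^\star$, then $h(\lambda)\ge(1+\eps)\log n$. Chernoff's bound gives $\Prob(\oper E^c)\le2ne^{-h(\lambda)}=o(1)$, and Theorem \ref{thm:main}(i) applies.

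For the converse we may take $\lambda=(1-\eps)\lambda^\star$, since both obstructions become more likely as $\lambda$ decreases. If $\lambda^\star=2r$, then $|\Omega|<r(2n-r)$ with probability $1-o(1)$. Otherwise $\lambda_0>2r$, which forces $\lambda_0=O(\log n)$. In that case $\lambda\ge r$ and $h(\lambda)\le(1-\eps)\log n$. By Stirling's formula, a given row has exactly $r-1$ observations with probability at least $n^{-1+\eps-o(1)}$. The rows are independent, so $\Prob(\oper E)=o(1)$. In both cases Theorem \ref{thm:main}(ii) applies. \qed

\end{document}
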